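\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks[4]
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tO}{\widetilde{\Omega}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ext}{\omega_{\mathrm{ext}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}

\title[Maxwell's equations in time-varying media]{An inverse boundary value problem for Maxwell's equations in time-varying media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study Maxwell's equations in a lossless isotropic medium whose permittivity and permeability are smooth functions of both space and time. If the medium is initially at rest, the impedance map determines both coefficients at every point from which a signal can reach the boundary, with no condition on the geometry of the rays. Any open part of the boundary suffices when the time variation stays away from the boundary. If the medium is never at rest, the local impedance map still determines both coefficients in every region of space-time that has a strictly convex foliation.
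\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded connected open set with smooth boundary. We study the system
\begin{equation}\label{maxwell}
\partial_t(\mu\mathcal{H})=-\nabla\times\mathcal{E},\qquad \partial_t(\varepsilon\mathcal{E})=\nabla\times\mathcal{H}\qquad\text{in }\R\times\Omega,
\end{equation}
for the electric field $\mathcal{E}$ and the magnetic field $\mathcal{H}$. The permittivity $\varepsilon(t,x)$ and the permeability $\mu(t,x)$ are smooth positive functions on $\R\times\overline\Omega$, and the pair $(\varepsilon,\mu)$ will be called a \emph{medium}. See \cite{Gal} for the physics of media that vary in time.

Fix an open interval $I$ and a nonempty open set $\Gamma\subset\partial\Omega$. For a tangential field $f\in C_c^\infty(I\times\Gamma)$, solve \eqref{maxwell} with
\[
\nu\times\mathcal{E}|_{\R\times\partial\Omega}=f,\qquad \mathcal{E}=\mathcal{H}=0\quad\text{for }t\ll0,
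\]
where $\nu$ is the outward unit normal. The \emph{impedance map on $I\times\Gamma$} is
\[
\Lambda_{\varepsilon,\mu}:f\mapsto\nu\times\mathcal{H}|_{I\times\Gamma}.
\]
We ask whether it determines $\varepsilon$ and $\mu$.

For static media this question has a long history. The problem at a fixed frequency was solved in \cite{OPS}. In the time domain, the Boundary Control method gives uniqueness in the lossless case \cite{BG,BI,KLS}, also from an arbitrary $\Gamma$ \cite{KLS}. Conducting media were treated by geometric optics in \cite{Ro}. Zhai \cite{Zh} followed that approach and recovered permittivity, permeability and conductivity from partial data under a convex foliation condition, by inverting the lens relation and two ray transforms.

These methods do not extend to time-dependent coefficients. There is no reduction to a fixed frequency. The unique continuation theorem \cite{Ta} behind the Boundary Control method fails without analyticity in time \cite{Al}. Geometric optics leads to a Lorentzian scattering relation and to light ray transforms \cite{SY}, for which the inversion theorems used in \cite{Zh} are not available. Even for the scalar wave equation, the literature requires additional structure. Eskin \cite{Es} assumes analyticity in time. Lower order terms are recovered under curvature bounds in \cite{AFO1,AFO2}, from boundary and final time data in \cite{KRS}, and under a caustic-free foliation by light cones in \cite{FO}. For an unknown metric, Oksanen, Rakesh and Salo proved the rigidity of Minkowski space \cite{ORS1} and a semiglobal uniqueness theorem \cite{ORS2}; metrics with a special separated form are treated in \cite{CJLT}. Counterexamples are given in \cite{OS}. We are not aware of an earlier uniqueness theorem for \eqref{maxwell} with time-dependent coefficients.

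Let $c=(\varepsilon\mu)^{-1/2}$ be the wave speed and $g=-\mathrm{d}t^2+c^{-2}\mathrm{d}x^2$ the associated Lorentzian metric. A \emph{signal} is a Lipschitz curve $t\mapsto(t,x(t))$ with $|\dot x|\le c$, and a \emph{ray} is a null geodesic of $g$ parametrized by $t$. Our first result needs no assumption on the rays.

\begin{theorem}\label{rest}
Let $(\varepsilon_j,\mu_j)$, $j=1,2$, be two media that do not depend on $t$ for $t\le0$.
\begin{enumerate}
\item[(a)] Let $0<T\le\infty$. If the impedance maps on $(-\infty,T)\times\partial\Omega$ are equal, then the media agree at every point from which a signal of the first medium reaches $\partial\Omega$ before time $T$.
\item[(b)] Assume also that neither medium depends on $t$ for $x\notin\Omega_0$, where $\Omega_0\subset\Omega$ is compact and $\Omega\setminus\Omega_0$ is connected. If the impedance maps on $\R\times\Gamma$ are equal for some nonempty open $\Gamma\subset\partial\Omega$, then the media agree at every point from which a signal of the first medium reaches $\partial\Omega$.
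\end{enumerate}
\end{theorem}

The initial state of the medium is not assumed known. Caustics and trapped rays are allowed, and the variation in time may be arbitrarily large and fast. By finite speed of propagation, the region in the theorem is optimal up to its boundary. If $c_1$ is bounded below and measurements are taken for all time, that region is $\R\times\overline\Omega$.

For media that are never at rest we use a space-time version of the foliation condition in \cite{SUV,Zh}.

\begin{definition}
A function $\kappa\in C^\infty(\R\times\overline\Omega)$ defines a strictly convex foliation of $K=\{\kappa\le1\}$, based on $I\times\Gamma$, if $K$ is a compact subset of $I\times(\Omega\cup\Gamma)$ and, at every point of $K$,
\[
|\partial_t\kappa|<c|\nabla\kappa|,\qquad \Hess_g\kappa(\zeta,\zeta)<0\ \text{ for all null }\zeta\neq0\text{ with }\mathrm{d}\kappa(\zeta)=0.
\]
\end{definition}

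Throughout, $\nabla$ denotes the gradient in $x$, and $\partial=(\partial_t,\nabla)$.

\begin{theorem}\label{foliation}
Suppose that two media have the same impedance map on $I\times\Gamma$. If $K$ has a strictly convex foliation based on $I\times\Gamma$ with respect to the first medium, then the media agree on $K$.
\end{theorem}

For example, let $\partial\Omega$ be strictly convex at $x_0\in\Gamma$ for the metric $c(t_0,\cdot)^{-2}\mathrm{d}x^2$, where $t_0\in I$. Near $(t_0,x_0)$, take for $\kappa$ a large multiple of
\[
\operatorname{dist}(x,\partial\Omega)+\eta\big(|x-x_0|^2+(t-t_0)^2\big),
\]
with $\eta>0$ small. It follows that the medium is determined near $(t_0,x_0)$, whatever its dependence on time. Also, a static foliation $\kappa_0(x)$ as in \cite{Zh} gives the foliation $\kappa_0(x)+\eta(t-t_0)^2$ for small $\eta$ and long $I$. This foliation persists under $C^1$-small time-dependent perturbations of $c$.

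The conductivity is zero in both theorems. The proofs use reciprocity and the absence of free charge, and we do not recover a conductivity as \cite{Zh} does in the static case.

No ray transform is inverted. We add a forward and a backward progressing wave with the same front, so that their singularities cancel. The sum is a smooth solution, and its Taylor coefficients at the front are the amplitudes of geometric optics. A weighted estimate for this solution then controls the amplitudes better than their transport equations do. Joining two waves along a characteristic surface is an idea of Rakesh and Salo \cite{RS}, who built on the method of Bukhgeim and Klibanov \cite{BK}. Families of delayed waves are used for time-dependent coefficients in \cite{KRS,ORS1,FO}, and eikonal functions are used to compare metrics in \cite{ORS1,ORS2}. Here the waves are matched to infinite order, along a single ray on which the media are already known to agree. This is what removes global assumptions on the rays.

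Maxwell's equations bring a further difficulty. The weighted estimate costs two derivatives of the coefficients, and these must be recovered from the amplitudes without loss. We do this with an identity expressing the shear of the wave front through the first two amplitudes (Lemma \ref{shear}). It is related to Robinson's theorem that null electromagnetic fields propagate along shear-free rays \cite{Rob}.

\section{Geometric optics}\label{GO}

We use the unknown $V=(D,B)=(\varepsilon\mathcal{E},\mu\mathcal{H})$.% Operators on pairs of vector fields.
On pairs of vector fields define
\[
Q=\operatorname{diag}(\varepsilon^{-1},\mu^{-1}),\qquad \cC(A,A')=(-\nabla\times A',\nabla\times A),
\]
\[
\cM=\partial_t+\cC Q,\qquad \cN=\partial_t+Q\cC .
\]
Then \eqref{maxwell} reads $\cM V=0$. Since $\cM\cC=\cC\cN$, a solution of $\cN W=0$ is a potential for the divergence-free solution $V=\cC W$. Put $y=\frac14\log(\varepsilon/\mu)$, so that $\varepsilon^{-1}=ce^{-2y}$ and $\mu^{-1}=ce^{2y}$. It is equivalent to determine $(\varepsilon,\mu)$ or $(c,y)$.

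A \emph{phase} is a smooth real solution of
\begin{equation}\label{eikonal}
\partial_t\phi=c|\nabla\phi|,\qquad\nabla\phi\neq0 .
\end{equation}
To a phase we associate
\[
\lambda=|\nabla\phi|,\qquad\theta=-\nabla\phi/\lambda,\qquad\Pi=\mathrm{Id}-\theta\otimes\theta,\qquad L=\partial_t+c\,\theta\cdot\nabla .
\]
The integral curves of $L$ are rays, and $\phi$ is nondecreasing along every signal.

Let $\tau\in\R$ be a delay parameter. The series $W\sim\sum_{k\ge1}a_k(\phi-\tau)^k/k!$, with real coefficients $a_k(t,x)$, formally solves $\cN W=0$ if
\begin{equation}\label{transport}
\big(\partial_t\phi+Q\cC(\nabla\phi)\big)a_{k+1}+\cN a_k=0,\qquad k\ge0,\quad a_0=0 .
\end{equation}
Here $\cC(\xi)$ is the symmetric matrix obtained by replacing $\nabla$ with $\xi$. The eigenvalues of $Q\cC(\xi)$ are $0$ and $\pm c|\xi|$, each of multiplicity two, so the usual construction \cite{Lax,Rau} applies. The matrix in \eqref{transport} has a two-dimensional kernel. The component of $a_k$ in this kernel solves a linear ordinary differential equation along the rays, and can be prescribed at one time. The remaining component is determined by $a_{k-1}$. In particular, supports propagate along rays.

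The corresponding field is $\cC W\sim\sum_{k\ge0}v_k(\phi-\tau)^k/k!$, where
\begin{equation}\label{av}
Qv_k=-(\partial_t\phi)a_{k+1}-\partial_ta_k .
\end{equation}
We call $(v_k)_{k\geq0}$ a \emph{sequence of amplitudes} for $\phi$. Write $v_k=(D_k,B_k)=(e^y\be_k,e^{-y}\bh_k)$. From $\cM\cC=\cC\cN$ we obtain, for $k\ge-1$ and with $v_{-1}=0$,
\begin{align}
c\lambda(\be_{k+1}+\theta\times\bh_{k+1})&=-\partial_t\be_k-(\partial_ty)\be_k+\nabla\times(c\bh_k)+c\nabla y\times\bh_k,\label{amp1}\\
c\lambda(\bh_{k+1}-\theta\times\be_{k+1})&=-\partial_t\bh_k+(\partial_ty)\bh_k-\nabla\times(c\be_k)+c\nabla y\times\be_k.\label{amp2}
\end{align}
For $k=-1$ this gives
\begin{equation}\label{polar}
\be_0\perp\theta,\qquad\bh_0=\theta\times\be_0,\qquad |D_0|=e^{2y}|B_0| .
\end{equation}

For a symmetric $3\times3$ matrix $H$ set
\[
H^\circ=H-\tfrac13(\tr H)\mathrm{Id},\qquad H^\theta=\Pi H\Pi-\tfrac12\tr(\Pi H\Pi)\,\Pi .
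\]
The shape operator of the wave front at a fixed time is $S=-\lambda^{-1}\Pi(\nabla^2\phi)\Pi$. Its trace-free part $\Sigma=-\lambda^{-1}(\nabla^2\phi)^\theta$ is the \emph{shear}.

\begin{lemma}\label{shear}
Every sequence of amplitudes satisfies
\begin{equation}\label{shearid}
\lambda(\Pi\be_1+\theta\times\bh_1)=\Sigma\be_0-c^{-1}(Ly)\be_0 .
\end{equation}
\end{lemma}

\begin{proof}
Take $k=0$, apply $\Pi$ to \eqref{amp1} and $\theta\times$ to \eqref{amp2}, and add. The left side becomes $2c\lambda(\Pi\be_1+\theta\times\bh_1)$.

By \eqref{polar} we have $\theta\times\bh_0=-\be_0$, and $\partial_t\theta\times\bh_0$ is parallel to $\theta$. Hence $\theta\times\partial_t\bh_0=-\Pi\partial_t\be_0$, so the time derivatives of the amplitudes cancel. Moreover
\[
\Pi(\nabla y\times\bh_0)=\theta\times(\nabla y\times\be_0)=-(\theta\cdot\nabla y)\be_0 ,
\]
so the terms containing $y$ add up to $-2(Ly)\be_0$.

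Finally put $u=c\be_0$. Since $\theta\cdot u=0$,
\begin{align*}
\nabla\times(\theta\times u)&=(\nabla\cdot u)\theta-(\nabla\cdot\theta)u+(u\cdot\nabla)\theta-(\theta\cdot\nabla)u,\\
\theta\times(\nabla\times u)&=-\textstyle\sum_iu_i\nabla\theta_i-(\theta\cdot\nabla)u .
\end{align*}
The projection by $\Pi$ of the difference is $-(\tr S)u+2Su=2c\Sigma\be_0$.
\end{proof}

Call a finite set $\Theta$ of unit vectors \emph{spanning} if the vectors $(1,\theta)$, $\theta\in\Theta$, span $\R^4$, and if $H^\theta=0$ for all $\theta\in\Theta$ implies $H^\circ=0$. This property is stable under small perturbations.

Every nonempty open subset of the sphere contains a spanning set. Indeed, such a subset lies in no plane. If $H^\theta$ vanishes on it, then $H^\theta=0$ for all $\theta$ by analyticity. Thus $Hu\cdot u'=0$ whenever $u\perp u'$, which means $H^\circ=0$. By finite dimensionality, finitely many $\theta$ suffice.

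When two media are compared, $\delta$ denotes the first quantity minus the second, as in $\delta c=c_1-c_2$. We write $|\nabla^{\le m}u|$ and $|\partial^{\le m}u|$ for the sum of the moduli of the spatial, respectively all, derivatives of order at most $m$.

\begin{lemma}\label{pointwise}
On an open set, let finitely many pairs of phases $(\phi_1,\phi_2)$ for two media be given. Suppose that each $\phi_j$ carries two sequences of amplitudes $(v^1_{j,k})$, $(v^2_{j,k})$ with $v^1_{j,0},v^2_{j,0}$ everywhere linearly independent. Suppose also that the directions of the phases $\phi_1$ form a spanning set at each point. Then, on compact subsets,
\begin{equation}\label{pointest}
|(\nabla^2\delta c)^\circ|+|\nabla^2\delta y|\le C\mathcal{R},
\end{equation}
where, with the outer sum running over all pairs of phases,
\[
\mathcal{R}=|\nabla^{\le1}\delta c|+|\nabla^{\le1}\delta y|+\sum\Big(|\nabla^{\le2}\delta\phi|+\sum_{k=0,1}\ \sum_{l=1,2}|\partial^{\le1}\delta v_k^l|\Big).
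\]
\end{lemma}

\begin{proof}
Fix one medium and one phase, and put $\bv=(v_0^1,v_1^1,v_0^2,v_1^2)$. By \eqref{polar}, $y$ is a function of $\bv$, and $\be_0^1,\be_0^2$ is a basis of $\theta^\perp$. Hence \eqref{shearid} determines the matrix $\Sigma-c^{-1}(Ly)\Pi$ from $\nabla\phi$ and $\bv$. Separating its trace, we obtain
\begin{equation}\label{universal}
y=F_0(\bv),\qquad c^{-1}\partial_ty+\theta\cdot\nabla y=F_1(\nabla\phi,\bv),\qquad\Sigma=F_2(\nabla\phi,\bv).
\end{equation}
Here and below the $F_i$ are smooth near the values of their arguments, and they do not depend on the medium.

The first identity gives $|\partial_t\delta y|\le C\mathcal{R}$. Differentiate the second in $x^i$ and subtract the results for the two media. This yields
\[
|c_1^{-1}\partial_t\partial_i\delta y+\theta_1\cdot\nabla\partial_i\delta y|\le C\mathcal{R},
\]
where $\theta_1$ is the direction of $\phi_1$. Since the vectors $(1,\theta_1)$ span $\R^4$, we get $|\nabla^2\delta y|\le C\mathcal{R}$.

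Differentiating \eqref{eikonal} once and twice in $x$ gives
\[
L\nabla\phi=\lambda\nabla c,\qquad L\nabla^2\phi=\lambda\nabla^2c+F_3(c,\nabla c,\nabla\phi,\nabla^2\phi).
\]
Therefore, applying $L$ to the third identity in \eqref{universal}, we find
\[
(\nabla^2c)^\theta=F_4(c,\nabla c,\nabla\phi,\nabla^2\phi,\bv,\partial\bv).
\]
Subtraction gives $|(\nabla^2\delta c)^{\theta_1}|\le C\mathcal{R}$, and the spanning property completes the proof.
\end{proof}

No time derivative of $\delta c$ appears in \eqref{pointest}. A bound for such a derivative cannot be expected, because a reparametrization of time preserves the form of \eqref{maxwell}. The estimates in Section \ref{interior} must therefore involve spatial derivatives of the coefficients only.

\section{Boundary determination}

\begin{theorem}\label{jets}
If two media have the same impedance map on $I\times\Gamma$, then $\delta\varepsilon$ and $\delta\mu$ vanish to infinite order on $I\times\Gamma$.
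\end{theorem}

\begin{proof}
We use the familiar method of solutions concentrated in a boundary layer. Writing $\mathcal{E}=-\partial_tA$ and $\mu\mathcal{H}=\nabla\times A$ turns \eqref{maxwell} into
\[
P_jA:=\partial_t(\varepsilon_j\partial_tA)+\nabla\times(\mu_j^{-1}\nabla\times A)=0 .
\]
The associated Hermitian form is
\[
\mathsf{B}_j(A,A')=\int_{I\times\Omega}\big(\mu_j^{-1}\nabla\times A\cdot\overline{\nabla\times A'}-\varepsilon_j\partial_tA\cdot\overline{\partial_tA'}\big)\,\mathrm{d}x\,\mathrm{d}t .
\]
Take boundary normal coordinates $(x',x^3)$ near a point of $I\times\Gamma$. Fix $\xi'\ne0$ and a small $\xi_0\ne0$, and set
\[
m_j(t,x')=\big(|\xi'|^2-\varepsilon_j\mu_j\xi_0^2\big)^{1/2}\big|_{x^3=0}>0 .
\]
Let $n(x')$ be a unit tangent field orthogonal to $\xi'$, and let $\chi(t,x')$ be a real cutoff with small support. For any $N$ we construct
\[
A_j=e^{\mathrm{i}(\xi_0t+\xi'\cdot x')/h}\sum_{l=0}^Nh^lb_{j,l}(t,x',x^3/h),\qquad b_{j,0}=\chi\, n\,e^{-m_jr},
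\]
cut off for $x^3$ outside a small interval, such that $\|P_jA_j\|_{L^2}=O(h^{N-1})$. Here $r=x^3/h$. Each $b_{j,l}$ is $e^{-m_jr}$ times a polynomial in $r$, and its tangential part vanishes at $r=0$ when $l\ge1$.

To do so, expand the coefficients of $h^2P_j$ in $x^3=hr$. All terms preserve the class of profiles just described. With $\zeta=\mathrm{i}\xi'-\nu\partial_r$, the leading term is
\[
P_j^0b=\mu_j^{-1}\big((m_j^2-\partial_r^2)b+\zeta(\zeta\cdot b)\big),
\]
and it annihilates $b_{j,0}$. It remains to solve $P_j^0b=F$ in this class, with zero tangential part at $r=0$. Put $u=-\zeta\cdot F/(\varepsilon_j\xi_0^2)$ and solve
\[
(m_j^2-\partial_r^2)b=\mu_jF-\zeta u .
\]
Use the Dirichlet condition for the tangential components and the Neumann condition $\zeta\cdot b=u$ at $r=0$ for the normal one. Then $\zeta\cdot b-u$ decays, vanishes at $r=0$, and is annihilated by $m_j^2-\partial_r^2$. So it is zero, and $P_j^0b=F$.

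The fields $A_1,A_2$ have the same tangential trace, which is compactly supported in $I\times\Gamma$. The exact forward solution $\widetilde A_j$ with this trace differs from $A_j$ by $O(h^{N-1})$ in the energy norm. By Green's formula and the equality of the impedance maps, $\mathsf{B}_1(\widetilde A_1,A_2)=\mathsf{B}_2(\widetilde A_2,A_2)$. Green's formula also gives $\mathsf{B}_2(A_1-A_2,A_2)=O(h^{N-1})$. Hence
\begin{equation}\label{aless}
(\mathsf{B}_1-\mathsf{B}_2)(A_1,A_2)=O(h^{N-2}).
\end{equation}
Suppose inductively that, for some $k\ge0$,
\[
\delta\varepsilon=(x^3)^k\alpha(t,x')+O((x^3)^{k+1}),\qquad\delta(\mu^{-1})=(x^3)^k\beta(t,x')+O((x^3)^{k+1}).
\]
Take $N>k+1$, multiply \eqref{aless} by $h^{1-k}$ and let $h\to0$. We obtain
\[
\int\frac{k!\,\chi^2}{(m_1+m_2)^{k+1}}\Big((|\xi'|^2+m_1m_2)\beta-\xi_0^2\alpha\Big)\,\mathrm{d}S\,\mathrm{d}t=0 .
\]
Since $\chi$ is arbitrary, the bracket vanishes. Letting $\xi_0\to0$ gives $\beta=0$, and then $\alpha=0$.
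\end{proof}

Theorem \ref{jets} allows us to replace boundary sources by interior ones. Choose a bounded connected smooth domain $\tO\supset\Omega$ such that $\partial\Omega\cap\tO$ is nonempty and has compact closure in $\Gamma$. It may be chosen to contain any given compact subset of $\Gamma$. If $\Gamma=\partial\Omega$, we take a ball containing $\overline\Omega$.

Extend $\log\varepsilon_1$ and $\log\mu_1$ to functions with compact support in $x$, by a linear extension operator in $x$ that uses only values close to $\partial\Omega$. Let the second medium equal the first in
\[
\ext=I\times(\tO\setminus\overline\Omega).
\]
By Theorem \ref{jets} it is smooth up to the boundary of $\tO$, and we extend it to $I\times\R^3$ in the same manner. If the media agree to infinite order on all of $I\times\partial\Omega$, we simply take them equal outside $\Omega$.

We write $J_j^+(E)$ and $J_j^-(E)$ for the causal future and past of a set $E$ in $(I\times\R^3,g_j)$, and $I_j^-(E)$ for its chronological past. Signals are uniformly Lipschitz on compact time intervals. Hence limits of signals are signals, and the causal relation is closed.

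We use the standard energy theory for $\cM_jV=F$ in $I\times\tO$ with $\nu\times D=0$ on $I\times\partial\tO$. The forward and backward solutions depend continuously on $F\in L^2$ and are supported in $J_j^\pm(\supp F)$. For compactly supported $G\in H^1(I\times\tO)$, let $\cG_j^\pm G$ denote the forward and backward solutions with $F=\cC G$. They are divergence-free. If $G$ is smooth, they are smooth up to the boundary, by differentiation in $t$ and the div-curl estimates. Smooth dependence on parameters is preserved.

We say that the media \emph{have the same response} in an open set $U\subset I\times\tO$ if $\cG_1^\pm G=\cG_2^\pm G$ in $U$ for all $G\in C_c^\infty(U)$.

\begin{lemma}\label{response}
Suppose that the impedance maps on $I\times\Gamma$ are equal.
\begin{enumerate}
\item[(i)] The media have the same response in $\ext$.
\item[(ii)] Let $U\supset\ext$ be an open set on which the media agree. Suppose that every smooth divergence-free solution of $\cM_1w=0$ in $U$ that vanishes in $\ext$ is zero. Then the media have the same response in $U$.
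\end{enumerate}
\end{lemma}

\begin{proof}
We first prove the reciprocity relation
\begin{equation}\label{recip}
\int\cG_j^+G\cdot G'=\int G\cdot\cG_j^-G' .
\end{equation}
Let $V=\cG_j^+G$, and let $W$ solve $\partial_tW=G-Q_jV$ and vanish at early times. Then $V=\cC W$, and the first component of $W$ has zero tangential trace. Define $V',W'$ similarly from $\cG_j^-G'$, with $W'$ vanishing at late times. Both $\cC$ and $\partial_t$ are skew-symmetric on such fields, so $\int V\cdot\partial_tW'=\int\partial_tW\cdot V'$. Adding $\int V\cdot Q_jV'$ gives \eqref{recip}.

(i) Let $G\in C_c^\infty(\ext)$. The tangential trace on $\partial\Omega$ of the electric field of $\cG_1^+G$ is smooth, vanishes at early times, and is supported over a compact subset of $\Gamma$. Solve \eqref{maxwell} for the second medium with this boundary value. By hypothesis and causality, the tangential magnetic fields agree on $I\times\Gamma$. So this solution, continued by $\cG_1^+G$ in $\ext$, solves the problem that defines $\cG_2^+G$. This proves the claim for $\cG^+$, and \eqref{recip} gives it for $\cG^-$.

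(ii) For any $G$, the difference $w=\cG_1^\pm G-\cG_2^\pm G$ is a divergence-free solution of $\cM_1w=0$ in $U$. If $G\in C_c^\infty(\ext)$, then $w=0$ in $\ext$, and hence in $U$. By \eqref{recip} it follows that $w=0$ in $\ext$ for all $G\in C_c^\infty(U)$. Using the hypothesis again, $w=0$ in $U$.
\end{proof}

\section{Interior determination}\label{interior}

\subsection{Smooth solutions that carry the amplitudes}
Let $\omega\subset I\times\tO$ be an open set on which the media agree. Let $\gamma\subset I\times\tO$ be a ray of the first medium from a point $z$ to a later point $p$. We make the following assumptions.
\begin{enumerate}
\item[(H1)] The media agree to infinite order along $\gamma$, and they agree in a neighborhood $N$ of $p$. In particular, $\gamma$ is a ray of both.
\item[(H2)] In each medium, $\gamma$ is the only signal from $z$ to $p$.
\item[(H3)] The continuation of $\gamma$ lies in $\omega$ at all times shortly before $z$.
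\item[(H4)] In $\omega$ we have $\cG_1^+G=\cG_2^+G$ for $G\in C_c^\infty(\omega)$, and $\cG_1^-G=\cG_2^-G$ for $G\in C_c^\infty(N)$.
\end{enumerate}
By density, (H4) extends to compactly supported $H^1$ sources.

\begin{proposition}\label{waves}
Under \textup{(H1)--(H4)} there are a neighborhood $X$ of $z$ and phases and amplitudes on $X$ that satisfy the hypotheses of Lemma \ref{pointwise} and have the following property. For each pair of phases and $l=1,2$, there are fields $V_j^l\in C^\infty(X\times\R_\tau)$ with
\begin{gather}
\cM_jV_j^l=0,\qquad\nabla\cdot V_j^l=0,\qquad v_{j,k}^l=(-\partial_\tau)^kV_j^l\big|_{\tau=\phi_j},\label{trace}\\
\phi_1=\phi_2\quad\text{and}\quad V_1^l=V_2^l\qquad\text{in }\omega\cap X.\label{agree}
\end{gather}
\end{proposition}

\begin{proof}
\emph{The phases.} Let $t_0$ be the time coordinate of $z$. Choose $t_+>t_0$ so that $\gamma(t_+)$ precedes $p$ and the part of $\gamma$ between them lies in $N$. Let $p'$ be a point of $\gamma$ strictly between $\gamma(t_+)$ and $p$.

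No earlier point of $\gamma$ is conjugate to $p'$. Otherwise that point could be joined to $p$ by a timelike curve \cite[Proposition 10.48]{ON}, contrary to (H2). Consequently the rays near $\gamma$ that meet the line $\{x=x(p')\}$ simply cover a neighborhood of $\gamma([t_0,t_+])$. Their arrival time at that line is a phase $\phi^0$ of the first medium.

For small $\xi\in\R^3$, let $\phi_j^\xi$ be the phase of medium $j$ that equals $\phi^0+\xi\cdot x$ at $t=t_+$. By (H1), the two ray flows have the same linearization along $\gamma$. So all $\phi_j^\xi$ exist on a fixed neighborhood $X_1\subset I\times\tO$ of $\gamma([t_0,t_+])$.

The function $\partial_\xi\phi_1^\xi|_{\xi=0}$ is constant along rays and equals $x$ at $t=t_+$. Its spatial Jacobian is therefore invertible, and $\xi\mapsto\nabla\phi_1^\xi(z)$ is a local diffeomorphism. Thus every neighborhood of $\xi=0$ contains finitely many $\xi$ whose directions at $z$ form a spanning set. It remains to treat one sufficiently small $\xi$, which we drop from the notation.

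There is a neighborhood $X_2\subset X_1$ of $\gamma([t_0,t_+])$ such that every signal of either medium with endpoints in $X_2$ stays in $X_1$. If not, a limit of signals would contradict (H2). Since $\phi_j$ is nondecreasing along signals in $X_1$,
\begin{equation}\label{onesided}
\begin{split}
&\supp G\subset X_2\cap\{\pm(\phi_j-\tau)\ge0\}\\
&\qquad\Longrightarrow\quad\cG_j^\pm G=0\ \text{ in }X_2\cap\{\pm(\phi_j-\tau)<0\}.
\end{split}
\end{equation}

\emph{The amplitudes.} By (H3) we can choose times
\[
t_-<t_1<t_2<t_0<t_3<t_+
\]
with $\gamma([t_-,t_+])\subset X_2$, $\gamma([t_-,t_2])\subset\omega$ and $\gamma([t_3,t_+])\subset N$. Solve \eqref{transport} backward from $t=t_+$, with the same data in both media. For $a_1$, take a cutoff equal to one near $\gamma(t_+)$, times either element of a local frame of the kernel. These are the choices $l=1,2$, and we now drop $l$ as well. For $k\ge2$ take zero data.

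Choose the support of the cutoff small, and then $\xi$ small. Then the rays carrying the coefficients $a_{j,k}$ lie in $X_2$ for $t_-\le t\le t_+$, in $\omega$ for $t\le t_2$, and in $N$ for $t\ge t_3$. Also, the two leading amplitudes are independent near $z$.

Sum the series by Borel's method:
\[
W_j=\sum_{k\ge1}\chi_0\big(R_k(\phi_j-\tau)\big)\,a_{j,k}\frac{(\phi_j-\tau)^k}{k!}.
\]
Here $\chi_0$ is a cutoff equal to one near $0$, and the same rapidly increasing sequence $R_k$ is used for $j=1,2$. We extend $W_j$ by zero in $x$. Let $W_j^\pm$ be the product of $W_j$ with the indicator function of $\{\pm(\phi_j-\tau)>0\}$.

At $\tau=\phi_j$ the field $W_j$ vanishes, and $\cN_jW_j$ vanishes to infinite order. Hence $W_j^\pm\in H^1$, and $r_j^\pm=\cN_jW_j^\pm$ is smooth in $(t,x,\tau)$. By construction, $W_1^\pm=W_2^\pm$ for $t\ge t_3$.

\emph{The backward wave.} Take $\chi\in C_c^\infty((t_-,t_+))$ with $\chi=1$ on $[t_1,t_3]$. Then
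\[
\chi\,\cC W_j^-=\cG_j^-\big(\chi r_j^-+\chi'W_j^-\big).
\]
Let $G^-$ be the part of $\chi'W_j^-$ in $t\ge t_3$. It is supported in $N$ and does not depend on $j$. The other part has no effect for $t>t_1$. Thus
\begin{equation}\label{back}
\cC W_j^-=\cG_j^-G^-+\cG_j^-(\chi r_j^-),\qquad t_1<t<t_3 .
\end{equation}
By (H4), $\cC W_1^--\cC W_2^-$ is smooth in $(t,x,\tau)$ over $\omega'=\omega\cap\{t_1<t<t_3\}$.

Fix a point of $\omega'$. As a function of $\tau$, the field $\cC W_j^-$ is smooth except at $\tau=\phi_j$, where its $k$th derivative jumps by $(-1)^kv_{j,k}$. So either all $v_{j,k}$ vanish at that point, or $\phi_1=\phi_2$ and $v_{1,k}=v_{2,k}$ there for all $k$.

Let $\omega''\subset\omega'$ be the open set where some $v_{j,k}$ is nonzero. The recursion \eqref{av} shows that $a_{1,k}=a_{2,k}$ in $\omega''$, and that all $a_{j,k}$ vanish in $\omega'\setminus\overline{\omega''}$. By continuity, $W_1^\pm=W_2^\pm$ in $\omega'$. Since the leading amplitude is nonzero near $z$, we also have $\phi_1=\phi_2$ in $\omega$ near $z$.

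\emph{The forward wave.} Take $\widetilde\chi\in C_c^\infty((t_1,t_+))$ with $\widetilde\chi=1$ on $[t_2,t_3]$. Let $G^+$ be the part of $\widetilde\chi'W_j^+$ in $t\le t_2$. It is supported in $\omega'$, so it does not depend on $j$. As before,
\begin{equation}\label{forw}
\cC W_j^+=\cG_j^+G^++\cG_j^+(\widetilde\chi r_j^+),\qquad t_2<t<t_3 .
\end{equation}
For $t_2<t<t_3$ we now define, using \eqref{back} and \eqref{forw},
\[
V_j:=\cG_j^+G^++\cG_j^-G^-=\cC W_j-\cG_j^+(\widetilde\chi r_j^+)-\cG_j^-(\chi r_j^-).
\]
The first expression shows that $V_j$ is a divergence-free solution, and by (H4) that $V_1=V_2$ in $\omega$. The second shows that $V_j$ is smooth in $(t,x,\tau)$. By \eqref{onesided}, each of its last two terms vanishes on one side of $\tau=\phi_j$, and hence to infinite order there. So $V_j$ has the same Taylor series at $\tau=\phi_j$ as $\cC W_j$. This proves \eqref{trace} and \eqref{agree}.
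\end{proof}

\subsection{Weighted estimates}
Let $\psi$ be a smooth real function near a point $z'$. We call $\psi$ \emph{admissible} at $z'$ if $\psi(z')=0$, $\nabla\psi(z')\ne0$, and one of the following holds at $z'$:
\begin{enumerate}
\item[(S)] $\partial_t\psi>c_1|\nabla\psi|$;
\item[(T)] $|\partial_t\psi|<c_1|\nabla\psi|$, and $\Hess_{g_1}\psi(\zeta,\zeta)<0$ for all null $\zeta\ne0$ with $\mathrm{d}\psi(\zeta)=0$.
\end{enumerate}
The condition $\nabla\psi\ne0$ excludes the surfaces $t=\mathrm{const}$, across which one could reparametrize time. For a ball $\mathcal{B}$ centered at $z'$ and constants $M,\eta>0$, put
\[
\rho=e^{-M\psi}-1-\eta|(t,x)-z'|^2,\qquad\|u\|_s=\|e^{s\rho}u\|_{L^2(\mathcal{B})}.
\]

\begin{lemma}\label{weights}
Let $\psi$ be admissible at $z'$. Let finitely many real vector fields $\widetilde L$ be given, each agreeing to first order at $z'$ with the field $L$ of some phase of the first medium. Then $M$ and $\eta$ can be chosen so that, for small $\mathcal{B}$, large $s$ and $w,u\in C_c^\infty(\mathcal{B})$,
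\begin{align}
s^{1/2}\|w\|_s&\le C\big(\|\cM_1w\|_s+\|\nabla\cdot w\|_s\big),\label{E1}\\
s^{1/2}\|u\|_s&\le C\|\widetilde Lu\|_s,\label{E2}\\
s^2\|u\|_s+s\|\nabla u\|_s+\|\nabla^2u\|_s&\le C\|(\nabla^2u)^\circ\|_s.\label{E3}
\end{align}
\end{lemma}

\begin{proof}
We may take $w$ and $u$ real. In case (S) let $M=\eta=1$ and write $Q_1w=(E,H)$. Integration by parts gives
\[
\int e^{2s\rho}Q_1w\cdot\cM_1w=-s\int e^{2s\rho}\big((\partial_t\rho)\,Q_1w\cdot w+2\nabla\rho\cdot E\times H\big)+O(\|w\|_s^2).
\]
We have $2|E\times H|\le c_1Q_1w\cdot w$ and $-\partial_t\rho>c_1|\nabla\rho|$. This proves \eqref{E1}.

In case (T) the level surface of $-\psi$ is strongly pseudoconvex for $P=\partial_t^2-c_1^2\Delta$. Put $P_s=e^{s\rho}Pe^{-s\rho}$ and $Z_s=(s^2-\partial_t^2-\Delta)^{1/2}$. For large $M$ and small $\eta$, H\"ormander's Carleman estimate \cite[Theorem 28.2.3 and Proposition 28.3.3]{Ho} states that
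\[
s^{1/2}\|Z_s\tilde u\|_{L^2}\le C\|P_s\tilde u\|_{L^2}
\]
for large $s$ and for $\tilde u$ supported in a ball $\mathcal{B}'$ around $z'$. Take $\mathcal{B}\Subset\mathcal{B}'$ and $\chi\in C_c^\infty(\mathcal{B}')$ equal to one near $\overline{\mathcal{B}}$. For $\tilde u\in C_c^\infty(\mathcal{B})$, apply the estimate to $\chi Z_s^{-1}\tilde u$. The operators $[P_s,\chi Z_s^{-1}]$ and $sZ_s[\chi,Z_s^{-1}]$ are bounded on $L^2$ uniformly in $s$. Hence, for large $s$,
\[
s^{1/2}\|\tilde u\|_{L^2}\le C\|Z_s^{-1}P_s\tilde u\|_{L^2}.
\]
Now $Pw=(\partial_t-\cC Q_1)\cM_1w-c_1^2\nabla(\nabla\cdot w)+P'w$, where $P'$ has order one. For any first order operator $P''$, the operator $Z_s^{-1}e^{s\rho}P''e^{-s\rho}$ is uniformly bounded. Taking $\tilde u=e^{s\rho}w$ and absorbing the term from $P'$ gives \eqref{E1}.

For \eqref{E2}, put $\tilde u=e^{s\rho}u$. Then
\[
\|\widetilde L\tilde u-s(\widetilde L\rho)\tilde u\|_{L^2}^2\ge s\int\big(s(\widetilde L\rho)^2+\widetilde L^2\rho+(\widetilde L\rho)\operatorname{div}\widetilde L\big)\tilde u^2 .
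\]
The bracket is bounded below by a positive constant near $z'$, for large $s$, provided that $L\rho(z')\ne0$ or $L^2\rho(z')>0$. In case (S) the first alternative holds. In case (T), if $L\rho(z')=0$, then at $z'$
\[
L^2\rho=\Hess_{g_1}\rho(L,L)=-M\Hess_{g_1}\psi(L,L)+O(\eta),
\]
which is positive for small $\eta$.

Finally, for $\zeta\in\mathbb{C}^3$,
\[
|(\zeta\otimes\zeta)^\circ|^2=|\zeta|^4-\tfrac13|\zeta\cdot\zeta|^2\ge\tfrac23|\zeta|^4 .
\]
Take $\zeta=\mathrm{i}\xi-s\nabla\rho(z')$ and note that $\nabla\rho(z')\ne0$. By Plancherel's theorem, \eqref{E3} holds for the weight $\nabla\rho(z')\cdot x$. Passing to the weight $\rho$ changes the conjugated operator by terms bounded by $C\operatorname{diam}(\mathcal{B})(s|\nabla\tilde u|+s^2|\tilde u|)+Cs|\tilde u|$. These are absorbed when $\mathcal{B}$ is small and $s$ is large.
\end{proof}

On $\{\psi\ge0\}$ the weight $\rho$ is negative except at $z'$. Multiplying by a cutoff equal to one near $z'$, we therefore obtain a number $d>0$ with the following property.
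\begin{enumerate}
\item[($*$)] Estimates \eqref{E1}--\eqref{E3} hold for all $w,u\in C^\infty(\overline{\mathcal{B}})$ that vanish on $\{\psi<0\}$, after adding $C'e^{-ds}$ to the right sides. The constant $C'$ depends on the $C^2$ norms of $w$ and $u$.
\end{enumerate}
In particular, a smooth divergence-free solution of $\cM_1w=0$ that vanishes on $\{\psi<0\}$ vanishes near $z'$.

\subsection{Local recovery of $\varepsilon$ and $\mu$}

\begin{proposition}\label{local}
Assume \textup{(H1)--(H4)}, and let $X$ be as in Proposition \ref{waves}. Suppose that $\psi$ is admissible at $z'\in X$ and that $\{\psi<0\}\subset\omega$ near $z'$. Then the media agree near $z'$.
\end{proposition}

\begin{proof}
Subtracting the eikonal equations for a pair of phases gives
\begin{equation}\label{deik}
\widetilde L\,\delta\phi=\lambda_2\,\delta c,\qquad\widetilde L=\partial_t-c_1\frac{\nabla\phi_1+\nabla\phi_2}{\lambda_1+\lambda_2}\cdot\nabla .
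\end{equation}
By \eqref{agree}, $\widetilde L$ equals the field $L$ of $\phi_1$ on $\{\psi<0\}$. So Lemma \ref{weights} applies to these fields. All differences below vanish on $\{\psi<0\}$, and we may use ($*$).

Write $a\preceq b$ if $a\le Cb+Ce^{-ds}$ for all large $s$, and put
\[
\mathsf{N}=\|\nabla^{\le2}\delta c\|_s+\|\nabla^{\le2}\delta y\|_s .
\]
By \eqref{E3} and Lemma \ref{pointwise},
\begin{equation}\label{NR}
\mathsf{N}\preceq\|\mathcal{R}\|_s .
\end{equation}
We will show that $\|\mathcal{R}\|_s\preceq s^{-1/2}\mathsf{N}$. First, \eqref{E3} gives
\begin{equation}\label{low}
\|\nabla^{\le1}\delta c\|_s+\|\nabla^{\le1}\delta y\|_s\preceq s^{-1}\mathsf{N}.
\end{equation}

Next apply \eqref{E2} to the spatial derivatives of $\delta\phi$ of order at most two. Their commutators with $\widetilde L$ involve only spatial derivatives of order at most two, and are absorbed for large $s$. Then use \eqref{deik} and \eqref{low} to bound $\partial_t\delta\phi$. We obtain
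\begin{equation}\label{phiest}
\|\nabla^{\le2}\delta\phi\|_s+\|\partial_t\delta\phi\|_s\preceq s^{-1/2}\mathsf{N}.
\end{equation}

Now fix a pair of phases and $l$. Let $\mathcal{T}$ be a compact interval containing the values of both phases on $\mathcal{B}$. For $\tau\in\mathcal{T}$ and $m\le3$, the field $w=\partial_\tau^m\delta V$ satisfies
\begin{equation}\label{weq}
\cM_1w=-\cC\big(\delta Q\,\partial_\tau^mV_2\big),\qquad\nabla\cdot w=0 .
\end{equation}
The right side contains no time derivative of $\delta Q$. Apply \eqref{E1} to $w$ and to its first spatial derivatives, and absorb the commutators. This gives $\|\nabla^{\le1}w\|_s\preceq s^{-1/2}\mathsf{N}$. Equation \eqref{weq} and \eqref{low} then bound $\partial_tw$ as well. Hence, uniformly in $\tau\in\mathcal{T}$,
\begin{equation}\label{Vest}
\|\partial^{\le1}\partial_\tau^m\delta V(\cdot,\tau)\|_s\preceq s^{-1/2}\mathsf{N},\qquad m\le3 .
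\end{equation}

By \eqref{trace}, $\delta v_k$ is the sum of $(-\partial_\tau)^k\delta V|_{\tau=\phi_1}$ and
\[
(-\partial_\tau)^kV_2\big|_{\tau=\phi_1}-(-\partial_\tau)^kV_2\big|_{\tau=\phi_2}.
\]
The latter is a smooth multiple of $\delta\phi$, because $V_2$ is smooth across its front. The embedding $W^{1,1}(\mathcal{T})\subset C(\mathcal{T})$ now gives, for $k=0,1$, the pointwise bound
\[
|\partial^{\le1}\delta v_k|\le C\sum_{m\le3}\int_{\mathcal{T}}|\partial^{\le1}\partial_\tau^m\delta V|\,\mathrm{d}\tau+C|\partial^{\le1}\delta\phi| .
\]
Together with \eqref{low}, \eqref{phiest} and \eqref{Vest}, this proves $\|\mathcal{R}\|_s\preceq s^{-1/2}\mathsf{N}$.

By \eqref{NR} we conclude that $\mathsf{N}\le Ce^{-ds}$ for large $s$. Letting $s\to\infty$ shows that $\delta c=\delta y=0$ on $\mathcal{B}\cap\{\rho>-d\}$, which is a neighborhood of $z'$.
\end{proof}

\subsection{Recovery of a medium initially at rest}
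We need two known facts about smooth static isotropic media.
\begin{enumerate}
\item[(K)] If two static media in $\Omega$ have the same impedance map on $(0,\infty)\times\Gamma$, they are equal \cite{KLS} (Theorem 2.20 of the arXiv version).
\item[(U)] Let $O'\subset O''$ be open sets, and let $w$ be a smooth divergence-free solution of a static Maxwell system in $(a,b)\times O''$ that vanishes in $(a,b)\times O'$. Then $w(t,x)=0$ whenever the travel time in $O''$ from $x$ to $O'$ is less than $\min(t-a,b-t)$. See \cite{EINT}, and also \cite{KLS}.
\end{enumerate}

\begin{proposition}\label{cones}
Let $I=(-\infty,T)$ with $T>0$, let $\Omega_0\subset\tO$ be compact, and put $O=\tO\setminus\Omega_0$. Suppose that the extended media are static for $t\le0$, agree outside $[0,\infty)\times\Omega_0$, and have the same response in $I\times O$. Then they agree on $J_1^-(p_0)$ for every $p_0\in I\times O$.
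\end{proposition}

\begin{proof}
Let $\cD\subset[0,T)\times\Omega_0$ be the support of $(\delta\varepsilon,\delta\mu)$, and put
\[
\omega=(I\times\tO)\setminus J_1^+(\cD).
\]
This set is open. For smooth $G$, the difference $w=\cG_1^\pm G-\cG_2^\pm G$ satisfies the boundary condition, and $\cM_1w$ is supported in $\cD$. Hence $w=0$ in $\omega$ provided that $w$ vanishes at early times.

For $\cG^+$ this is always so. For $\cG^-$ with $G\in C_c^\infty(I\times O)$, the field $w$ vanishes in $I\times O$ and solves a static system for $t<0$. By (U) it vanishes in all of $\tO$ for $t\ll0$. Thus (H4) holds with $N=I\times O$.

\emph{Choice of the ray.} Suppose that $J_1^-(p_0)$ meets $\cD$. Move $p_0$ backward in time, with $x$ fixed, to the earliest point $p_*$ whose causal past still meets $\cD$. Then
\begin{equation}\label{touch}
\cD\cap I_1^-(p_*)=\emptyset .
\end{equation}
So the media agree to infinite order on $J_1^-(p_*)$, which is the closure of $I_1^-(p_*)$.

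Choose $z\in\cD\cap J_1^-(p_*)$ with the least time coordinate. Then
\begin{equation}\label{first}
\cD\cap J_1^-(z)=\{z\}.
\end{equation}
By \eqref{touch}, every signal of the first medium from a point of $\cD$ to $p_*$ is an unbroken ray \cite[Proposition 10.46]{ON}. Take such a ray from $z$. Stop it at the first point $p$ whose spatial distance from $\Omega_0$ equals a small positive number, and call the resulting segment $\gamma$. Then $\gamma\subset I\times\tO$, $p\in I\times O$, and $p$ strictly precedes $p_*$.

Condition (H1) holds because $\gamma\subset J_1^-(p_*)$, and (H3) follows from \eqref{first}. Any signal of the first medium from $z$ to $p$, continued along the ray to $p_*$, must be an unbroken ray. So it equals $\gamma$.

To obtain (H2) for the second medium, it suffices to show that $J_2^-(p)\subset J_1^-(p_*)$, since $c_1=c_2$ on the latter set. Consider a signal of the second medium that ends in the open set $I_1^-(p_*)$. Traced backward, it cannot leave this set. Indeed, up to a first exit it would be a signal of the first medium, so the exit point would itself lie in $I_1^-(p_*)$. Now every point of $I_2^-(p)$ is joined by a signal of the second medium to $p-(\eta,0)\in I_1^-(p_*)$, for small $\eta>0$. Hence $I_2^-(p)\subset I_1^-(p_*)$, and we take closures.

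Thus (H1)--(H4) hold. Let $X$ be the neighborhood of $z$ given by Proposition \ref{waves}.

\emph{Choice of the surface.} Let $q$ be a point of $\gamma$ shortly after $z$. Near $z$, let $\phi$ be the arrival time of rays of the first medium at the line $\{x=x(q)\}$, minus $t(q)$. This is a phase with $\phi(z)=0$. We have $\{\phi\le0\}\subset J_1^-(q)$, and $\phi\ge0$ on $\cD$ by \eqref{touch}.

Fix a small closed ball $\mathcal{B}_0\subset X$ around $z$. For $\eta>0$, let $z_\eta$ minimize $\phi+\eta t$ on $\cD\cap\mathcal{B}_0$. Comparison with $z$ gives $t(z_\eta)\le t(z)$ and $0\le\phi(z_\eta)\le C\eta$. So any limit point $z^*$ of $z_\eta$ as $\eta\to0$ lies in $\cD\cap J_1^-(q)$, and $t(z^*)=t(z)$ by the choice of $z$. A signal from $z^*$ to $q$, continued along the ray to $p_*$, is unbroken. Hence $z^*=z$, that is, $z_\eta\to z$.

By \eqref{first} and compactness, every signal of the first medium from $\cD$ to a point sufficiently close to $z$ lies in $\mathcal{B}_0$. Fix $\eta$ so small that this applies to all points near $z_\eta$, and put
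\[
\psi=\phi+\eta t-(\phi+\eta t)(z_\eta).
\]
The function $\psi$ is nonnegative on $\cD\cap\mathcal{B}_0$ and increases along signals. Therefore $\{\psi<0\}\subset\omega$ near $z_\eta$. Moreover $\nabla\psi=\nabla\phi\ne0$ and $\partial_t\psi=c_1|\nabla\psi|+\eta$, so $\psi$ is admissible of type (S). By Proposition \ref{local} the media agree near $z_\eta$. This contradicts $z_\eta\in\cD$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rest}]
By translation in time, the data on $(-\infty,0)\times\Gamma$ determine the impedance map of the initial static medium for all times. By (K), the media agree for $t\le0$.

For (a), apply Proposition \ref{cones} with $\Omega_0=\overline\Omega$. The responses agree in $I\times O=\ext$ by Lemma \ref{response}(i). A signal that reaches $\partial\Omega$ before time $T$ can be continued to a point of $I\times O$, so its starting point lies in some $J_1^-(p_0)$.

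For (b), the extended media are static outside $\Omega_0$, and hence equal there. The set $O=\tO\setminus\Omega_0$ is connected. By (U) and Lemma \ref{response}(ii), the responses agree in $\R\times O$. A signal from $\Omega_0$ to $\partial\Omega$ passes through $O$, and Proposition \ref{cones} applies again.
\end{proof}

\subsection{Recovery along a convex foliation}

\begin{proof}[Proof of Theorem \ref{foliation}]
We strip layers as in \cite{SUV}. Choose $\tO$ so that $K\subset I\times\tO$, and extend $\kappa$ smoothly to a neighborhood of $K$. For $q\le1$ put
\[
\omega_q=\ext\cup\{z\in K:\kappa(z)<q\}.
\]
This set is open, and near any point of $K$ it contains $\{\kappa<q\}$. For each $z\in K$, the function $\kappa-\kappa(z)$ is admissible of type (T) at $z$.

Let $q$ be the largest number $q\le1$ such that the media agree on $\omega_q$. It exists because $\omega_q=\ext$ for $q\le\min_K\kappa$. Suppose that $q<1$.

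We first check that the responses agree in $\omega_q$. Let $w$ be a smooth divergence-free solution of $\cM_1w=0$ in $\omega_q$ that vanishes in $\ext$. If $w\ne0$, then by compactness of $K$ the function $\kappa$ attains its minimum on $\supp w$ at some point of $\omega_q$. By the unique continuation statement following ($*$), $w$ vanishes near that point, which is a contradiction. So Lemma \ref{response}(ii) applies with $U=\omega_q$.

Now let $z\in K$ with $\kappa(z)=q$. The level surface through $z$ is timelike, so some ray of the first medium is tangent to it at $z$. By strict convexity this ray lies in $\{\kappa<q\}$, and hence in $\omega_q$, shortly before and shortly after $z$. Let $\gamma$ be a short segment of it starting at $z$.

Conditions (H1), (H3) and (H4) hold with $\omega=N=\omega_q$. Condition (H2) holds because a short null geodesic is the only causal curve between its endpoints. Proposition \ref{local}, with $z'=z$ and $\psi=\kappa-q$, shows that the media agree near $z$.

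By compactness of $K$, the media then agree on $\omega_{q'}$ for some $q'>q$. This contradicts the choice of $q$, so $q=1$. The remaining points of $K$ either lie on $I\times\Gamma$, where Theorem \ref{jets} applies, or are limits of points of $\omega_1$.
\end{proof}

\end{document}
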